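\documentclass[reqno,11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb}
\allowdisplaybreaks[4]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\FM}{\mathbf{M}}
\newcommand{\bM}{\overline{\mathbf{M}}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\CU}{\mathcal{U}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\vps}{\varepsilon}
\newcommand{\pa}{\partial}

\title[From Einstein-Boltzmann to Einstein-Euler]{Hydrodynamic limit of the Einstein-Boltzmann system\\ with large initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
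We derive the Einstein-Euler system from the Einstein-Boltzmann system on spatially compact spacetimes, for hard spheres and for every cross section bounded from above and below. The initial datum is an arbitrary smooth solution of the constraint equations whose distribution function has no vacuum and decays exponentially in momentum. It need not be small, symmetric or close to local equilibrium. When the Knudsen number $\vps$ is small, the kinetic solution exists on any compact slab on which the fluid solution is smooth. The metric converges at the rate $\vps$, and so does the distribution function once a nonlinear initial layer is subtracted. The proof builds on the interplay between energy estimates around a local and a global Maxwellian, introduced by Lei, Liu, Xiao and Zhao for the Landau equation. Here the two Maxwellians enter one weight, in a proportion that relaxes from $1$ to $\vps$ across the layer.
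\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

General relativity describes a self-gravitating gas either by a distribution function or as a perfect fluid. Passing from the first description to the second is the general relativistic form of the hydrodynamic limit in Hilbert's sixth problem. The formal derivation is classical, cf. \cite{Israel,Ehlers,CK}, but we know of no proof in which the metric is one of the unknowns.

The kinetic model studied here is the rescaled Einstein-Boltzmann system
\begin{equation}\label{EB}
\mathrm{Ric}(g)-\tfrac12R(g)g+\Lambda g=8\pi T[F],\qquad \CX_gF=\frac1\vps Q(F,F)
\end{equation}
on $[0,t_0]\times\Sigma$. Here $\vps>0$ is the Knudsen number, $\Lambda\in\R$, and $\Sigma$ is a closed orientable $3$-manifold. The metric $g$ has signature $(-,+,+,+)$ and the slices $\{t\}\times\Sigma$ are spacelike. Since $\Sigma$ is parallelizable, we can fix a global frame $X_1,X_2,X_3$ on it. Let $e_1,e_2,e_3$ be its Gram-Schmidt orthonormalization for $g$, let $e_0$ be the future unit normal of the slices, and write $\nabla_{e_a}e_b=\Gamma_{ab}^ce_c$. The particles have unit mass and momentum $p^ae_a$, where $p=(p^0,\bp)$ and $p^0=\sqrt{1+|\bp|^2}$. For $F=F(t,x,\bp)\ge0$,
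$$
\CX_g=p^ae_a-\Gamma^i_{ab}p^ap^b\pa_{p^i},\qquad T^{ab}[F]=\int p^ap^bF\,d\pi_p,\qquad J^a[F]=\int p^aF\,d\pi_p,\qquad d\pi_p=\frac{d\bp}{p^0}.
$$

We denote the Minkowski product of four-vectors by $p\cdot q$ and set $\varrho=\varrho(p,q)=\sqrt{(p-q)\cdot(p-q)}$ and $s=\varrho^2+4$. In the rest frame of $p+q$, the incoming momenta $p,q$ are $\frac12(\sqrt s,\pm\varrho\Omega_0)$ and the outgoing momenta $p',q'$ are $\frac12(\sqrt s,\pm\varrho\Omega)$, with $\Omega_0,\Omega\in\mathbb S^2$. The collision operator is
$$
Q(F,F)(p)=\iint\varrho\sqrt s\,\sigma(\varrho,\Omega\cdot\Omega_0)\big[F(p')F(q')-F(p)F(q)\big]\,d\Omega\,d\pi_q .
$$
We assume only that the cross section is measurable and that
\begin{equation}\label{sig}
0<\sigma_0\le\sigma\le\sigma_1<\infty .
\end{equation}
Constant $\sigma$ is the case of hard spheres. Without changing $Q(F,F)$, we take $\sigma$ to be even in its second argument.

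An initial datum for \eqref{EB} consists of a Riemannian metric $\gamma$ on $\Sigma$, a second fundamental form $K$ and a function $F_0\ge0$, subject to the constraints
\begin{equation}\label{constr}
R(\gamma)-|K|^2+(\mathrm{tr}K)^2=2\Lambda+16\pi\!\int p^0F_0\,d\bp,\qquad
(\mathrm{div}K-d\,\mathrm{tr}K)(e_i)=8\pi\!\int p^iF_0\,d\bp .
\end{equation}
Our aim is to let $\vps\to0$ with this datum held fixed. We begin with the formal picture.

\subsection{The expansion and the reduced system}

\subsubsection{Expansion with an initial layer}
Let $\psi=(1,p^0,p^1,p^2,p^3)$ and $U[F]=\int\psi F\,d\bp$. A (relativistic) Maxwellian is an integrable function of the form
\begin{equation}\label{max}
\FM=e^{z\cdot\psi}=\frac{n}{4\pi\theta K_2(1/\theta)}\exp\Big(\frac{u\cdot p}{\theta}\Big),\qquad z\in\R^5 .
\end{equation}
Here $n,\theta>0$, $u$ is a future unit timelike vector, and $K_2$ is the modified Bessel function. The admissible $z$ form an open convex set. On it, $z\mapsto U[\FM]$ is the gradient of $\int e^{z\cdot\psi}d\bp$, whose Hessian is positive definite. Hence this map is a diffeomorphism onto an open set.

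Let $\FM_0(x,\cdot)$ be the Maxwellian with $U[\FM_0]=U[F_0]$. Its existence is classical, and also follows from Step 2 in the proof of Proposition \ref{layer}. Write $\CC=Q/p^0$, let $\ell=1/e_0(t)$ be the lapse, and let $\ell_0$ be its initial value. The leading terms of Hilbert's expansion, corrected near $t=0$, are
$$
g^\vps=\bar g+O(\vps),\qquad F^\vps=\bM(t,x,\bp)+G^h(t/\vps,x,\bp)+O(\vps).
$$
Here $[\bar g,\bM]$ solves the fluid system \eqref{EE} below, and $G^h=F^h-\FM_0$, where
\begin{equation}\label{hom}
\pa_\tau F^h=\ell_0(x)\,\CC(F^h,F^h),\qquad F^h(0)=F_0 .
\end{equation}

\subsubsection{The reduced system}
We use the wave gauge relative to $\bar g$. Let $\mathsf H$ be the $g$-trace of the difference of the Levi-Civita connections of $g$ and $\bar g$. We replace the first equation of \eqref{EB} by
\begin{equation}\label{wave}
\mathrm{Ric}_{\alpha\beta}-\nabla_{(\alpha}\mathsf H_{\beta)}=8\pi\big(T_{\alpha\beta}-\tfrac12g_{\alpha\beta}\,\mathrm{tr}_gT\big)+\Lambda g_{\alpha\beta},\qquad [g,\pa_tg]_{t=0}=[\bar g,\pa_t\bar g]_{t=0}.
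\end{equation}
This is a quasilinear wave system with principal part $-\frac12g^{\alpha\beta}\pa_\alpha\pa_\beta$, cf. \cite{CB}. We collect in a vector $w$ the components of $g$ in the frame $\pa_t,X_1,X_2,X_3$, together with their first derivatives along this frame.

Let $Z$ stand for any of the nine vector fields
\begin{equation}\label{Z}
X_i,\qquad p^i\pa_{p^j}-p^j\pa_{p^i}\quad(i<j),\qquad p^0\pa_{p^i}.
\end{equation}
The last six generate the Lorentz group and are denoted by $L$. The frame $e_a$ is orthonormal, so for each $a$ the matrix $(\Gamma^c_{ab})$ lies in the Lorentz algebra. The Boltzmann equation therefore reads
\begin{equation}\label{kin}
\CT F=\frac{\ell}{\vps}\CC(F,F),\qquad \CT:=\frac{\ell}{p^0}\CX_g=\pa_t+\sum_Zc_ZZ,\qquad c_Z=\sum_a\frac{p^a}{p^0}c_{Z,a}(x,w),
\end{equation}
with smooth functions $c_{Z,a}$. Note that $\CC$ does not depend on the metric, and that all iterated $L$-derivatives of $p^a/p^0$ are bounded.

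\subsection{Notations}
We write $A\lesssim B$ if $A\le CB$ with $C$ independent of $\vps$. The letter $\delta$ denotes small positive constants of the same kind. The pairings in $L^2(d\bp)$ and $L^2(dx\,d\bp)$ are $(\cdot,\cdot)$ and $\langle\cdot,\cdot\rangle$, where $dx$ is a fixed smooth volume on $\Sigma$. For a weight $N>0$, let $|f|_N^2=(Nf,f)$ and $\|f\|_N^2=\langle Nf,f\rangle$. A product of $|I|$ of the fields \eqref{Z} is written $Z^I$, and
$$
\|F\|_{k,\lambda}^2=\sum_{|I|\le k}\iint|Z^IF|^2e^{\lambda p^0}\,d\bp\,dx .
$$
The space $H^k$ is $H^k(\Sigma)$. Given $\FM$, we let $\Pi$ be the orthogonal projection of $L^2(\FM\,d\bp)$ onto the span of the components of $\psi$, and we set $\phi^\perp=\phi-\Pi\phi$.

\subsection{Solutions of fluid equations}
For the Maxwellian \eqref{max} one has $J=nu$ and $T=(\rho+n\theta)u\otimes u+n\theta g^{-1}$, with $\rho=3n\theta+nK_1(1/\theta)/K_2(1/\theta)$, cf. \cite{CK}. The Einstein-Euler system for this equation of state is
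\begin{equation}\label{EE}
\mathrm{Ric}(\bar g)-\tfrac12R(\bar g)\bar g+\Lambda\bar g=8\pi T[\bM],\qquad \mathrm{div}_{\bar g}J[\bM]=0,\qquad \mathrm{div}_{\bar g}T[\bM]=0 .
\end{equation}
For every metric and every $F$ one has, cf. \cite{Ehlers},
\begin{equation}\label{div}
\big[\mathrm{div}_gJ[F],\,\mathrm{div}_gT[F]\big]=\int\psi\,\CX_gF\,d\pi_p=\ell^{-1}(\CT F,\psi).
\end{equation}
Moreover, for $\FM=e^{z\cdot\psi}$,
\begin{equation}\label{sym}
(\CT\FM,\psi)=A^0(z)\pa_tz+\sum_iA^i(x,w,z)X_iz+B(x,w,z),
\end{equation}
where $A^0=\int\psi\otimes\psi\,\FM\,d\bp$ is positive definite, $A^i=\int c_{X_i}\psi\otimes\psi\,\FM\,d\bp$ is symmetric, and $B$ is smooth. In a wave gauge, \eqref{EE} is thus a wave system coupled to a symmetric hyperbolic one.

The constraints \eqref{constr} involve $F_0$ only through $U[F_0]$, so they also hold for $[\gamma,K,\FM_0]$. By the classical local theory \cite{CB,Majda}, this datum generates a smooth solution of \eqref{EE} on $[0,t_0]\times\Sigma$ for some $t_0>0$. Below, any such slab is allowed, however long. We write $\bar w,\bar z$ for the variables of the fluid solution.

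\subsection{Main result}

\begin{theorem}[Einstein-Euler limit of the Einstein-Boltzmann system]\label{main}
Assume that
\begin{itemize}
\item the cross section satisfies \eqref{sig};
\item $[\gamma,K,F_0]$ is smooth and satisfies \eqref{constr}, $F_0\ge0$, and $\int F_0(x,\bp)\,d\bp>0$ for all $x\in\Sigma$;
\item there is $\lambda_0>0$ such that $\|F_0\|_{k,\lambda_0}<\infty$ for all $k$;
\item $[\bar g,\bM]$ is a smooth solution of \eqref{EE} on $[0,t_0]\times\Sigma$, with spacelike slices and initial datum $[\gamma,K,\FM_0]$.
\end{itemize}
Then there is $\lambda>0$ with the following property. For every $k\in\mathbb N$ there are $\vps_0,\delta,C>0$ such that, for $0<\vps\le\vps_0$, the system \eqref{EB} with datum $[\gamma,K,F_0]$ has a smooth solution $[g^\vps,F^\vps]$ on all of $[0,t_0]\times\Sigma$. It satisfies $F^\vps\ge0$ and, for $0\le t\le t_0$,
\begin{gather}
\|g^\vps-\bar g\|_{H^{k+1}}+\|\pa_t(g^\vps-\bar g)\|_{H^k}+\big\|U[F^\vps]-U[\bM]\big\|_{H^k}\le C\vps,\label{res1}\\
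\big\|F^\vps(t)-\bM(t)-G^h(t/\vps)\big\|_{k,\lambda}\le C\vps,\qquad \|G^h(t/\vps)\|_{k,\lambda}\le Ce^{-\delta t/\vps}.\label{res2}
\end{gather}
\end{theorem}

\begin{remark}
Taking $F_0=\bM(0)$ shows that every smooth solution of \eqref{EE} on such a slab is a limit of solutions of \eqref{EB} with the same geometric data. No restriction is placed on the curvature, on the velocity of the fluid, or on the oscillation of its temperature. Vacuum regions, shocks and cross sections outside \eqref{sig} are not treated.
\end{remark}

\begin{remark}
The rate in \eqref{res2} cannot be improved in general. Suppose that $\|F^\vps-\bM\|_{2,\lambda}=o(\vps)$ uniformly on a time interval. By \eqref{bil} below, the right hand side of \eqref{kin} then tends to zero, so $\CX_{\bar g}\bM=0$ on that interval. This forces $u/\theta$ to be a Killing field there.
\end{remark}

\subsection{Literatures}
For the classical Boltzmann equation, the compressible Euler limit was proved by Nishida \cite{Nishida} and Ukai-Asano \cite{UA} for analytic data near equilibrium, and by Caflisch \cite{Caflisch} with a truncated Hilbert expansion. Caflisch's splitting of the remainder already involves both a local and a global Maxwellian. Lachowicz \cite{Lachowicz} added initial layers of small amplitude, and Guo-Jang-Jiang \cite{GJJ} developed an $L^2$-$L^\infty$ version of the expansion. For the Landau equation with Coulomb potential and small fluid solutions, the limit is due to Lei-Liu-Xiao-Zhao \cite{LLXZ}, see also \cite{LLXZ2}, and to Duan-Yang-Yu \cite{DYY}.

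The closest relativistic result is that of Speck-Strain \cite{SS}. They justified the Hilbert expansion in Minkowski space, for prepared data and for flows whose Maxwellian is controlled by a fixed global one. Electromagnetic fields were included by Guo-Xiao \cite{GX}, Landau collisions by Ouyang-Wu-Xiao \cite{OWX}, and a simultaneous Newtonian limit by Wang-Xiong-Zhang \cite{WXZ}. In all these works the spacetime is flat and fixed.

For the Einstein-Boltzmann system, local existence at fixed Knudsen number goes back to Bancel and Choquet-Bruhat \cite{BC}, under a regularity condition on the collision kernel. Lee-Rendall \cite{LR} discuss this condition and the positivity of solutions. That theory gives no lifespan uniform in $\vps$. To our knowledge, Theorem \ref{main} is the first derivation of the Einstein-Euler system from a collisional kinetic equation.

The trend to equilibrium for the relativistic Boltzmann equation was studied by Andr\'easson \cite{And} and Strain-Yun \cite{SY}. We need it under \eqref{sig} and in a weighted Sobolev norm, so we prove it in Section \ref{sec3}. The tools there are relativistic versions of known ones: the moment method of Bobylev \cite{Bob}, a Young inequality as in Gustafsson \cite{Gus}, the compactness of the gain term due to Lions \cite{Lions} and its link with the Radon transform due to Wennberg \cite{Wen}, and Perthame's Fourier characterization of equilibria \cite{Per}.

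\subsection{Strategies and ideas}
The linearized collision operator is symmetric and nonnegative for the weight $\FM^{-1}$, but the transport operator acting on this weight produces a factor which is unbounded in momentum. The idea of \cite{LLXZ} is to estimate the same unknown a second time, around a global Maxwellian $\mu$. Momenta are split at an $\vps$-dependent level. Below it the growth is absorbed by the dissipation, and above it by the second estimate. The two energies are then added with suitable powers of $\vps$. In \cite{LLXZ} the second estimate requires $\FM$ to be close to $\mu$.

We keep this splitting, but add the Maxwellians rather than the energies. The top order derivatives are measured with the weight $1/N$, where
$$
N=\FM+\eta(t)\mu,\qquad \mu=e^{-\lambda(t)p^0},\qquad \eta(t)\approx\vps+e^{-\delta t/\vps}.
$$
If $R=N\phi$, the quadratic form of the linearized operator is exactly the usual Dirichlet form of $\phi$ plus $\eta$ times a second form. The latter is coercive at large momenta as soon as $\FM\lesssim\mu$, so no closeness is needed. The cost is a growth rate $\eta/\vps$, whose time integral is bounded uniformly in $\vps$. In return, any source of size $\eta/\vps$ in $L^2(1/\mu)$ is harmless.

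To exploit this we use the macro-micro decomposition $F=\FM+G$ of Liu-Yang-Yu \cite{LYY}. An estimate around $\mu$ gives $G=O(\eta)$, with the loss of one derivative. After a correction of the top order unknown, every singular commutator contains a lower order derivative of $G$, and so has the admissible size $\eta/\vps$. The estimate with weight $1/N$ then recovers the lost derivative. This is a kinetic counterpart of the uniform estimates for hyperbolic relaxation systems, cf. Yong \cite{Yong}.

Gravity causes two further difficulties. First, the force grows linearly in $\bp$ and may blueshift the tail of $F$. We compensate by letting $\lambda(t)$ decrease, as with the time dependent weights in \cite{LLXZ,OWX}. Second, momentum derivatives must be controlled, and the plain derivatives $\pa_{p^i}$ interact badly with relativistic collisions, cf. \cite{GuoStrain}. We use the Lorentz fields instead, as in the vector field method for Vlasov matter \cite{FJS}. They express the force with bounded coefficients by \eqref{kin}, and by covariance they obey a Leibniz rule with $Q$, however rough $\sigma$ is.

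Section \ref{sec2} contains the estimates on the collision operator. Section \ref{sec3} constructs the initial layer, and Section \ref{sec4} proves Theorem \ref{main}.

\section{Preliminaries}\label{sec2}

On the set of collisions we use the measure
\begin{equation}\label{Xi}
d\Xi=\varrho\sqrt s\,\sigma\,d\Omega\,d\pi_pd\pi_q=2s\sigma\,\delta^4(p+q-p'-q')\,d\pi_pd\pi_qd\pi_{p'}d\pi_{q'} .
\end{equation}
It is invariant under Lorentz transformations and under each of the exchanges $p\leftrightarrow q$, $p'\leftrightarrow q'$ and $(p,q)\leftrightarrow(p',q')$. Define
$$
(\CC^+(f,h),\phi)=\int f(p)h(q)\phi(p')\,d\Xi,\qquad \nu[h](p)=\int b(p,q)h(q)\,d\bq,\qquad b=\frac{\varrho\sqrt s}{p^0q^0}\int\sigma\,d\Omega .
$$
The symmetric bilinear extension of $\CC$ and the linearized operator are
$$
\CC(f,h)=\CC^+(f,h)-\tfrac12f\nu[h]-\tfrac12h\nu[f],\qquad \CL_\FM R=-2\CC(\FM,R).
$$
One has $U[\CC(f,h)]=0$ and $\CL_\FM(\FM\psi)=0$. From $\varrho^2=2(p^0q^0-\bp\cdot\bq-1)$ we obtain
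\begin{equation}\label{elem}
s\le4p^0q^0,\qquad \varrho^2\ge\frac{|\bp-\bq|^2+|\bp\times\bq|^2}{p^0q^0},\qquad \varrho^2\ge\frac{p^0}{q^0}-2 .
\end{equation}
Consequently, for all $r,r'>0$,
\begin{equation}\label{b}
b\lesssim1,\qquad \inf\{b(p,q):\ |\bq|\le r,\ |\bp-\bq|\ge r'\}>0 .
\end{equation}

In this section $\mu=e^{-\lambda p^0}$. Constants are uniform when $\lambda$ stays in a compact subset of $(0,\infty)$, $\FM$ stays in a compact set of Maxwellians, and $\FM\le C\mu$.

\begin{lemma}\label{plane}
For every spacelike four-vector $\xi$ and every $\chi\ge0$,
$$
\iint\chi(q^0)\,\delta^4(q+\xi-q')\,d\pi_qd\pi_{q'}\le\frac{2\pi}{\sqrt{\xi\cdot\xi}}\int_1^\infty\chi(r)\,dr .
$$
\end{lemma}
\begin{proof}
Since $d\pi_{q'}=2\delta(q'\cdot q'+1)\mathbf 1_{q'^0>0}\,d^4q'$, the left hand side is at most $\int\chi(q^0)\delta(q\cdot\xi+\frac12\xi\cdot\xi)\,d\pi_q$. Choose a Lorentz frame in which $\xi=(0,\sqrt{\xi\cdot\xi},0,0)$ and the old time axis is $(u^0,u^1,0,0)$. The argument of $\chi$ becomes $u^0q^0-u^1q^1\ge1$. The delta function fixes $q^1$ and gives the factor $(\xi\cdot\xi)^{-1/2}$. Integration in the polar angle turns $dq^2dq^3/q^0$ into $2\pi\,dq^0$. The claim follows because $u^0\ge1$.
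\end{proof}

The next lemma collects the nonlinear estimates.

\begin{lemma}\label{nonlin}
It holds that
\begin{gather}
|\CC(f,h)|_{1/\mu}\lesssim|f|_{1/\mu}|h|_{1/\mu},\label{bil}\\
L\CC(f,h)=\CC(Lf,h)+\CC(f,Lh)-\frac{Lp^0}{p^0}\CC(f,h),\label{leib}\\
|\CC(f,f)|_{1/\mu}\lesssim|f/\mu|_{L^1}|f|_{1/\mu}.\label{young}
\end{gather}
The first two statements also hold for $\CC^+(f,h)$ and for $f\nu[h]$ separately.
\end{lemma}
\begin{proof}
Let $p_*$ be one of $p,q,p'$. By the Cauchy-Schwarz inequality,
$$
\Big(\int|f(p)h(q)\phi(p_*)|\,d\Xi\Big)^2\le\int\frac{f(p)^2h(q)^2}{\mu(p)\mu(q)}\,d\Xi\int\mu(p)\mu(q)\phi(p_*)^2\,d\Xi\lesssim|f|_{1/\mu}^2|h|_{1/\mu}^2|\phi|_\mu^2 .
$$
Here we used \eqref{b}, the identity $\mu(p)\mu(q)=\mu(p')\mu(q')$ and the symmetries of $d\Xi$. This proves \eqref{bil}.

Now let $f,h,\phi\in C_c^\infty$. The integral $\int f(p)h(q)\phi(p_*)\,d\Xi$ is unchanged when all three functions are composed with the flow of $L$. Differentiate along the flow and use the invariance of $d\pi_p$. This gives the Leibniz rule for each part of $p^0\CC$, which is \eqref{leib}. The general case follows by density.

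In \eqref{young} the loss term is covered by \eqref{b}. For the gain term set $A=1+1/\varrho(p',q)$. Then $|(\CC^+(f,f),\phi)|^2\le I_1I_2$, where
$$
I_1=\int|f(q)|\frac{f(p)^2}{\mu(p)}A\,d\Xi,\qquad I_2=\int\frac{|f(q)|}{\mu(q)}\,\mu(q')\mu(p')\phi(p')^2A^{-1}d\Xi .
$$
Since $\varrho(p',q)=\frac12\varrho|\Omega+\Omega_0|$, we have $\varrho\sqrt s\int A\,d\Omega\lesssim s\le4p^0q^0$. Hence $I_1\lesssim|f|_{L^1}|f|_{1/\mu}^2$. In $I_2$ use the second form of \eqref{Xi} and $s\le4p'^0q'^0$. Integrate in $(q',p)$ by Lemma \ref{plane}, with $\xi=p'-q$ and $\chi(r)=re^{-\lambda r}$. The resulting factor $1/\varrho(p',q)$ is at most $A$, so $I_2\lesssim|f/\mu|_{L^1}|\phi|_\mu^2$.
\end{proof}

We now come to the coercivity estimate which links the two Maxwellians. We use the classical fact that every $\phi\in L^2(\FM\,d\bp)$ with $\phi(p)+\phi(q)=\phi(p')+\phi(q')$ almost everywhere is a linear combination of the components of $\psi$, cf. \cite{DE,GS}. The kernel bound in the proof is of the type found in these two papers.

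\begin{lemma}\label{coer}
There is $\delta_0>0$ such that, for all $\eta>0$ and $R=(\FM+\eta\mu)\phi$,
\begin{equation}\label{co1}
(\CL_\FM R,\phi)\ge\delta_0\big(|\phi^\perp|_\FM^2+\eta|\phi|_\mu^2\big)-C\eta|\phi|_\FM^2 .
\end{equation}
Moreover, there is a constant $\eta_*>0$ such that the weight $N_*=\FM+\eta_*\mu$, which is comparable to $\mu$, satisfies
\begin{equation}\label{co2}
(\CL_\FM R,R/N_*)\ge\delta|R|_{1/\mu}^2-C|U[R]|^2 .
\end{equation}
\end{lemma}
\begin{proof}
Let $m$ be either $\FM$ or $\mu$, and put $f=\sqrt m\,\phi$. Then
\begin{equation}\label{form}
(\CL_\FM(m\phi),\phi)=\int\nu[\FM]f^2d\bp-\int m(p)\FM(q)\phi(p)\big[2\phi(p')-\phi(q)\big]d\Xi .
\end{equation}
By \eqref{b}, $\nu[\FM]$ is bounded above and below by positive constants. In both cases
$$
m(p)\FM(q)\lesssim m(p)m(q)=\sqrt{m(p)m(p')}\sqrt{m(q)m(q')} .
$$
Since $|\bp-\bp'|\le q^0+q'^0$, we also have $s\sqrt{m(q)m(q')}\lesssim p^0e^{-2\delta|\bp-\bp'|}e^{-\delta q^0}$. Apply Lemma \ref{plane} with $\xi=p-p'$, and then \eqref{elem}. It follows that the last integral in \eqref{form} is a quadratic form in $f\in L^2(d\bp)$ whose kernel is bounded by a multiple of
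$$
k_0(\bp,\bp')=\frac{e^{-\delta|\bp-\bp'|}}{|\bp-\bp'|+|\bp\times\bp'|}+e^{-\delta(p^0+p'^0)} .
$$
The kernel $k_0$ is symmetric and locally square integrable. The function $\int k_0\,d\bp'$ is bounded, and it tends to zero as $|\bp|\to\infty$ by dominated convergence. By Schur's test, the part of the kernel outside $\{|\bp|,|\bp'|\le r\}$ has operator norm $o(1)$ as $r\to\infty$. The remaining part is Hilbert-Schmidt.

For $m=\mu$ and $r$ large, this gives
\begin{equation}\label{tail}
(\CL_\FM(\mu\phi),\phi)\ge\delta_0|\phi|_\mu^2-C\int_{|\bp|\le r}\phi^2d\bp\ge\delta_0|\phi|_\mu^2-C|\phi|_\FM^2 .
\end{equation}
For $m=\FM$, the form \eqref{form} equals
$$
\tfrac14\int\FM(p)\FM(q)\big[\phi(p')+\phi(q')-\phi(p)-\phi(q)\big]^2d\Xi .
$$
It defines a nonnegative compact perturbation of $\nu[\FM]$, with null space spanned by $\sqrt\FM\,\psi$. By Weyl's theorem it is at least $\delta_0|\phi^\perp|_\FM^2$. Differentiating in $z$ does not affect the kernel bound, so the operator is norm continuous in $z$. Its null space has constant dimension, so $\delta_0$ is uniform. Adding $\eta$ times \eqref{tail} proves \eqref{co1}.

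Finally, $|\Pi\phi|_\FM\lesssim|U[\FM\phi]|\lesssim|U[R]|+\eta|\phi|_\mu$. The last term of \eqref{co1} is thus bounded by $C\eta\big(|\phi^\perp|_\FM^2+\eta^2|\phi|_\mu^2+|U[R]|^2\big)$. Fixing $\eta=\eta_*$ small gives \eqref{co2}.
\end{proof}

\section{The initial layer}\label{sec3}

In this section we solve \eqref{hom} for large data. Two lemmas are needed to identify its limit.

\begin{lemma}\label{compact}
Let $f_n,h_n$ be bounded in $L^\infty(\R^3)$ and supported in a fixed ball, and let $h_n\to0$ weakly. Then $\CC^+(f_n,h_n)\to0$ in $L^1$.
\end{lemma}
\begin{proof}
Write $\CC^+(f_n,h_n)=\int f_n(q)\,T_qh_n\,d\pi_q$, where
$$
(T_qh,\phi)=4\iint s\sigma\,h(p)\phi(p')\,\delta(q'\cdot q'+1)\mathbf 1_{q'^0>0}\,d\pi_pd\pi_{p'},\qquad q'=p+q-p' .
$$
By \eqref{b}, $|T_qh|_{L^1}\lesssim q^0|h|_{L^1}$. By dominated convergence it suffices to show that $|T_qh_n|_{L^1}\to0$ for each $q$, and by Lorentz invariance we may take $\bq=0$. In the variables $y=\bp/(p^0+1)$ and $y'=\bp'/(p'^0+1)$ one computes
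$$
q'\cdot q'+1=2(p^0+1)(p'^0+1)\big(|y'|^2-y\cdot y'\big).
$$
For bounded $\bp$, the measure defining $T_q$ therefore has an integrable, compactly supported density with respect to $\delta(y\cdot y'/|y'|-|y'|)\,dy\,dy'$. Approximate this density in $L^1$ by finite sums of products $a_1(y)a_2(y')$ with $a_1,a_2\in C_c$. The error is small uniformly in $n$, because $h_n$ is bounded.

We are left with the Radon transform of $\tilde h_n=a_1h_n$, evaluated on the plane $y\cdot y'/|y'|=|y'|$. By the Fourier slice theorem, its squared norm in $L^2(\mathbb S^2\times\R)$ is a constant times $\int|\mathcal F\tilde h_n(\xi)|^2|\xi|^{-2}d\xi$. This tends to zero, since $\mathcal F\tilde h_n$ is bounded in $L^2\cap L^\infty$ and tends to zero pointwise.
\end{proof}

\begin{lemma}\label{equil}
Let $F\ge0$ satisfy $0<\int Fe^{\lambda p^0}d\bp<\infty$ for some $\lambda>0$. If $F(p)F(q)=F(p')F(q')$ almost everywhere for $d\Xi$, then $F$ is a Maxwellian.
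\end{lemma}
\begin{proof}
For small $y\in\R^4$ let $V(y)=\int p\,e^{y\cdot p}F\,d\pi_p$, which is a timelike vector. Given $\xi\in\R^4$, the flow $\dot p^a=-\dot q^a=\epsilon^{abcd}\xi_bp_cq_d$ fixes $p+q$ and rotates $\Omega_0$. It preserves $d\pi_pd\pi_q$. It also preserves $F(p)F(q)$, which by hypothesis is a function of $p+q$. Differentiating $\iint e^{y\cdot p+\tilde y\cdot q}F(p)F(q)\,d\pi_pd\pi_q$ along these flows gives
$$
(y-\tilde y)\wedge V(y)\wedge V(\tilde y)=0 .
$$
Thus any two of the lines $y+\R V(y)$ meet in projective space. These lines fill an open set, so they do not lie in one $2$-plane. Hence they all pass through one point.

If this point were at infinity, then $\xi\cdot V\equiv0$ for some $\xi\neq0$. This would give $(\xi\cdot p)F=0$, which is impossible. So there is $y_0\in\R^4$ with $(y-y_0)\wedge V(y)=0$, that is,
$$
\int Fe^{y_0\cdot p}\,L\big(e^{-y_0\cdot p}e^{y\cdot p}\big)\,d\pi_p=0\qquad\text{for all }L .
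$$
By analyticity this also holds for imaginary $y$. Fourier inversion gives $L(Fe^{y_0\cdot p})=0$ in distributions for all $L$. Hence $F=Ce^{-y_0\cdot p}$.
\end{proof}

\begin{proposition}\label{layer}
Let $F_0$ be as in Theorem \ref{main}, and let $\mu=e^{-\lambda p^0}$ with $\lambda>0$ small enough. Then \eqref{hom} has a global nonnegative solution. For every $I$ there are $C_I,\delta_I>0$ such that
\begin{equation}\label{decay}
\sup_{x\in\Sigma}|Z^IG^h(\tau,x)|_{1/\mu}\le C_Ie^{-\delta_I\tau},\qquad\tau\ge0 .
\end{equation}
\end{proposition}
\begin{proof}
For $\lambda\le\lambda_0$, \eqref{bil} makes \eqref{hom} an ordinary differential equation in $L^2(1/\mu)$ with parameter $x$. Its maximal solution $F$ conserves $U[F]$. It is nonnegative, as one sees by treating the loss term implicitly in the Picard iteration. In Steps 1 and 2 we fix $x$ and rescale time so that $\ell_0=1$. The constants in Step 1 depend neither on $x$ nor on $\lambda$.

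\smallskip
\noindent\underline{\it Step 1. Exponential moments.}
The $H$-theorem and the conservation of energy bound both $\int F|\log F|\,d\bp$ and the time integral of the entropy production. Set
$$
d(\tau)=\int|F(p')F(q')-F(p)F(q)|\,d\Xi .
$$
Since $(a-a')\log(a/a')\ge4(\sqrt a-\sqrt{a'})^2$, the Cauchy-Schwarz inequality shows that $d\in L^2_\tau$. A fixed amount of the mass lies in a fixed ball, and by the entropy bound small balls carry little mass. Hence \eqref{b} gives $\nu[F]\ge\nu_0>0$.

Let $m_j=\int(p^0)^jF\,d\bp$. Boosting back from the rest frame of $p+q$ gives
$$
p'^0=\tfrac12(p^0+q^0)+\frac{\varrho}{2\sqrt s}(\bp+\bq)\cdot\Omega\le\tfrac12(p^0+q^0)(1+|\cos\vartheta|),
$$
where $\vartheta$ is the angle between $\Omega$ and $\bp+\bq$. Therefore
$$
m_j'\le\frac{C}{j+1}\sum_{i=0}^j\binom ji m_im_{j-i}-\nu_0m_j .
$$
There is $j_0\ge3$ such that, for $j\ge j_0$, the terms $i=0$ and $i=j$ are absorbed by $\frac12\nu_0m_j$. For $j=j_0$, H\"older's inequality and the conservation of $m_1$ bound the other terms by $Cm_j^{(j-2)/(j-1)}$. So $m_1,\dots,m_{j_0}$ are bounded. For $j>j_0$, the numbers $a_j=\sup_\tau m_j/j!$ satisfy
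$$
a_j\le\max\Big\{\frac{m_j(0)}{j!},\ C_1\max_{0<i<j}a_ia_{j-i}\Big\},
$$
with $C_1$ independent of $j$. Since $F_0$ has an exponential moment, we can choose $A$ such that $m_j(0)/j!\le A^j/C_1$ for all $j\ge1$ and $a_j\le A^j/C_1$ for $1\le j\le j_0$. By induction $a_j\le A^j/C_1$ for all $j\ge1$. Hence
\begin{equation}\label{expm}
\int Fe^{\lambda_1p^0}d\bp\le C,\qquad\lambda_1=1/(2A).
\end{equation}
From now on $\lambda\le\lambda_1/2$. Then \eqref{young}, \eqref{expm} and Gronwall's inequality show that $F$ is global.

\smallskip
\noindent\underline{\it Step 2. Convergence in $L^1$.}
Since $\pa_\tau F$ is bounded in $L^1$, the function $d$ is Lipschitz, and so $d(\tau)\to0$. Let $\tau_n\to\infty$ and $F_n=F(\tau_n)$. By Step 1, a subsequence converges weakly in $L^1$ to some $F_\infty$.

The truncations $F_n^r=F_n\mathbf 1_{\{F_n\le r,\,|\bp|\le r\}}$ approximate $F_n$ in $L^1$ as $r\to\infty$, uniformly in $n$. If $F_n^r\to F^r$ weakly along a subsequence, then by Lemma \ref{compact}
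$$
\CC^+(F_n^r,F_n^r)-\CC^+(F^r,F^r)=\CC^+(F_n^r+F^r,F_n^r-F^r)\to0\quad\text{in }L^1 .
$$
Thus the sequence $\CC^+(F_n,F_n)$ is relatively compact in $L^1$. Moreover,
$$
\big|F_n\nu[F_n]-\CC^+(F_n,F_n)\big|_{L^1}\le d(\tau_n),
$$
and $\nu[F_n]$ converges pointwise with values in $[\nu_0,C]$. It follows that $F_n\to F_\infty$ strongly. By Lemma \ref{equil}, $F_\infty$ is a Maxwellian, and $U[F_\infty]=U[F_0]$. So $F_\infty=\FM_0$. With \eqref{expm} we conclude that $|G^h(\tau)/\mu|_{L^1}\to0$.

\smallskip
\noindent\underline{\it Step 3. Exponential decay.}
The Maxwellians $\FM_0(x)$ depend smoothly on $x$, and we take $\lambda$ so small that $\FM_0\lesssim\mu^2$. We have $U[G^h]=0$ and
\begin{equation}\label{Gh}
\pa_\tau G^h+\ell_0\CL_{\FM_0}G^h=\ell_0\CC(G^h,G^h).
\end{equation}
By \eqref{co2} and \eqref{young},
$$
\pa_\tau|G^h|_{1/N_*}^2\le\big(-\delta+C|G^h/\mu|_{L^1}\big)|G^h|_{1/N_*}^2 .
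$$
Hence $|G^h(\tau,x)|_{1/\mu}\to0$ for each $x$. By \eqref{bil}, the same inequality holds with $|G^h|_{1/N_*}$ in place of $|G^h/\mu|_{L^1}$. So the decay is exponential once this norm is below a threshold independent of $x$. By continuous dependence and the compactness of $\Sigma$, all $x$ reach the threshold in a bounded time. This proves \eqref{decay} for $|I|=0$.

For $|I|\ge1$ we argue by induction. By \eqref{leib},
$$
\pa_\tau Z^IG^h+\ell_0\CL_{\FM_0}Z^IG^h=2\ell_0\CC(G^h,Z^IG^h)+S_I .
$$
The source $S_I$ involves only the derivatives $Z^{I'}G^h$ with $|I'|<|I|$, and each of its terms contains one of them. It therefore decays exponentially. The equation is linear in $Z^IG^h$ with bounded coefficients, so the regularity of $F_0$ persists.

If $Z^I$ contains no Lorentz field, then $U[Z^IG^h]=0$. Otherwise $Z^I=LZ^{I'}$, because $X_i$ and $L$ commute, and an integration by parts gives
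\begin{equation}\label{mom}
|U[Z^IG^h]|\lesssim|Z^{I'}G^h|_{1/\mu},\qquad|I'|=|I|-1 .
\end{equation}
Now \eqref{co2}, \eqref{bil} and Gronwall's inequality yield \eqref{decay}.
\end{proof}

\section{Hydrodynamic limit for the Einstein-Boltzmann system}\label{sec4}

Fix $k\ge8$. Let $\CU$ be a compact neighbourhood of the range of $[\bar w,\bar z]$ on which the metric is Lorentzian with spacelike slices and $z$ is admissible. Choose $\lambda_*>0$ so small that Proposition \ref{layer} applies and $\FM\lesssim e^{-2\lambda_*p^0}$ on $\CU$. By \eqref{kin} there is $K_0$ such that $|\CT p^0|\le K_0p^0$ on $\CU$. Set
$$
\lambda(t)=\lambda_*e^{-K_0t},\qquad\mu=e^{-\lambda(t)p^0},\qquad\|F(t)\|_j=\|F(t)\|_{j,\lambda(t)} .
$$
These choices do not depend on $k$, and they ensure that
\begin{equation}\label{Tmu}
\CT\mu\ge0 .
\end{equation}

The field $\CT$ has bounded divergence. Hence, for a positive weight $N$,
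\begin{equation}\label{ener}
\frac12\frac{d}{dt}\|\phi\|_N^2+\frac12\iint\phi^2\,\CT N\,d\bp\,dx=\langle\CT(N\phi),\phi\rangle+O\big(\|\phi\|_N^2\big).
\end{equation}
For the weights used below, this identity is justified by a cutoff $\chi(p^0/r)$ with $r\to\infty$. Indeed $\CT\chi(p^0/r)$ is bounded uniformly in $r$, and the only unbounded term has a sign by \eqref{Tmu}.

We use the following product rule without further comment. Suppose that the factors of a product, or the arguments of $\CC$, carry at most $k+1$ derivatives in total. Then all of them but one carry at most $k-3$ derivatives, and by $H^2\subset L^\infty$ these are bounded uniformly in $x$ by their norms of order $k-1$. In particular, a norm of order $k$ enters at most linearly. In the same way, Lemma \ref{nonlin} gives $\|\CC(f,h)\|_j\lesssim\|f\|_j\|h\|_j$ for $j\ge4$.

\subsection{The solution in the initial layer}

\begin{lemma}\label{local}
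For each $\vps>0$, the system \eqref{wave}, \eqref{kin} with $F(0)=F_0$ has a unique local smooth solution with $\|F\|_j$ locally bounded in time for all $j$. It satisfies $F\ge0$ and solves \eqref{EB}. It can be continued in $[0,t_0]$ as long as $w$ stays away from the boundary of the range allowed by $\CU$ and $\|w\|_{H^k}+\|F\|_k$ stays bounded.
\end{lemma}
\begin{proof}
The commutator of two fields \eqref{Z} is a combination of these fields with coefficients smooth in $x$. Hence $[\CT,Z^I]F$ is a sum of terms $a(x)(Z^{I'}c_Z)Z^{I''}F$ with $|I'|,|I''|\le|I|$ and $|I'|+|I''|\le|I|+1$. Together with \eqref{Tmu} and \eqref{ener} for $N=\mu$, this gives
\begin{equation}\label{trans}
\frac d{dt}\|F\|_k\le C(\|w\|_{H^k})\|F\|_k+\|\CT F\|_k .
\end{equation}
Also $\|T^{ab}[F]\|_{H^k}\lesssim\|F\|_k$.

Given $[w^n,F^n]$, define $w^{n+1}$ by the linear wave system obtained by freezing the coefficients and the lower order terms of \eqref{wave}. Define $F^{n+1}$ by
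$$
\CT^nF^{n+1}=\vps^{-1}\ell^n\big(\CC^+(F^n,F^n)-\nu[F^n]F^{n+1}\big).
$$
The characteristics are global because $|\CT^np^0|\le K_0p^0$, and the scheme preserves nonnegativity. By \eqref{trans}, Lemma \ref{nonlin} and the energy inequality for wave equations, on a short interval the iterates are bounded at order $k$ and contract at order $k-1$. The estimate at each higher order is linear in the highest norm. This gives existence, uniqueness, smoothness and the continuation criterion, as in \cite[Chapter 2]{Majda}.

By \eqref{div}, $\mathrm{div}_gT[F]=0$. The Bianchi identity then turns \eqref{wave} into a linear homogeneous wave system for $\mathsf H$. At $t=0$ we have $\mathsf H=0$ by the choice of data, and $\pa_t\mathsf H=0$ by \eqref{constr}. So $\mathsf H\equiv0$, exactly as in \cite{CB}, and \eqref{EB} holds.
\end{proof}

We first follow this solution for a bounded number of collision times.

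\begin{lemma}\label{short}
For every $\tau_1>0$ and all sufficiently small $\vps$, the solution exists on $[0,\vps\tau_1]$, and on this interval
$$
\|w-\bar w\|_{H^k}+\|F(t)-F^h(t/\vps)\|_k\le C(\tau_1)\vps .
$$
\end{lemma}
\begin{proof}
Let $D=F-F^h(t/\vps)$. We argue as long as $\|w-\bar w\|_{H^k}+\|D\|_k$ is below a small fixed constant. The source of the wave system for $g-\bar g$ is then bounded in $H^k$. Hence $\|w-\bar w\|_{H^k}+\|\ell-\ell_0\|_{H^k}\lesssim t$. Next,
$$
\CT D=\frac\ell\vps\CC(F+F^h,D)+\frac{\ell-\ell_0}\vps\CC(F^h,F^h)-\sum_Zc_ZZF^h .
$$
By \eqref{trans} and Proposition \ref{layer}, $\frac d{dt}\|D\|_k\lesssim1+(t+\|D\|_k)/\vps$. Gronwall's inequality and Lemma \ref{local} finish the proof.
\end{proof}

\subsection{The remainder}
Let $t_1=\vps\tau_1$. For $t\ge t_1$ we write
$$
F=\FM+G,\qquad\FM=e^{z\cdot\psi},\qquad U[G]=0 .
$$
Since $U[F^h]=U[\FM_0]$, Lemma \ref{short} shows that $z(t_1)$ is well defined for small $\vps$, and that
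\begin{equation}\label{start}
\|[w-\bar w,z-\bar z](t_1)\|_{H^k}+\|G(t_1)-G^h(\tau_1)\|_k\le C(\tau_1)\vps .
\end{equation}
The equations for the two parts are
\begin{gather}
\CT G+\frac\ell\vps\CL_\FM G=\frac\ell\vps\CC(G,G)-\CT\FM,\label{micro}\\
A^0\pa_tz+\sum_iA^iX_iz+B=-\sum_Z(c_ZZG,\psi).\label{macro}
\end{gather}
In \eqref{macro} we used \eqref{sym} and $U[\pa_tG]=0$.

We work on an interval $[t_1,t_2]\subset[0,t_0]$ under the {\it a priori} assumption
\begin{equation}\label{apriori}
\|[w-\bar w,z-\bar z]\|_{H^{k-1}}\le\delta_1,\qquad\|G\|_{k-1}\le\delta_1 .
\end{equation}
Here $\delta_1\le1$ is small enough to keep $[w,z]$ away from the boundary of $\CU$. The constants in this subsection do not depend on $\delta_1$, $\tau_1$ or $t_2$. Put
$$
Y(t)=1+\sup_{t_1\le t'\le t}\big(\|[w,z](t')\|_{H^k}+\|G(t')\|_k\big).
$$
By \eqref{start}, $Y(t_1)\lesssim1$ for small $\vps$. From \eqref{macro} we get $\|\pa_tz\|_{H^{k-2}}\lesssim1$ and $\|\pa_tz\|_{H^{k-1}}\lesssim Y$. Therefore
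\begin{equation}\label{TM}
|\CT\FM|\lesssim p^0\FM,\qquad\|\CT\FM\|_{k-2}\lesssim1,\qquad\|\CT\FM\|_{k-1}\lesssim Y .
\end{equation}

The first estimate is the one around the global Maxwellian.

\begin{proposition}\label{low}
Assume \eqref{apriori}, with $\delta_1$ and $\vps$ small. Let $j\in\{k-2,k-1\}$, and let $R$ satisfy
$$
\CT R+\frac\ell\vps\CL_\FM R=\frac\ell\vps\CC(H,R)+S,\qquad U[R]=0,\qquad\|H\|_{k-1}\le2\delta_1 .
$$
Then, for some $\delta_2>0$,
\begin{equation}\label{lowest}
\|R(t)\|_j\le C_2e^{-\delta_2(t-t_1)/\vps}\|R(t_1)\|_j+C_2\,\vps\sup_{[t_1,t]}\|S\|_j .
\end{equation}
\end{proposition}
\begin{proof}
For $|I|=i\le j$, apply $Z^I$ to the equation and pair the result with $Z^IR/N_*$. By \eqref{Tmu} and \eqref{TM}, $\CT N_*\ge-C\mu$. With the convention $\|R\|_{-1}=0$, we have
\begin{gather*}
\|[\CT,Z^I]R\|_{1/\mu}\lesssim\|R\|_j,\qquad\|Z^I(\ell\CC(H,R))\|_{1/\mu}\lesssim\delta_1\|R\|_j,\\
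\|[Z^I,\ell\CL_\FM]R\|_{1/\mu}+\|U[Z^IR]\|_{L^2(\Sigma)}\lesssim\|R\|_{i-1}.
\end{gather*}
The bound on the moments is proved as in \eqref{mom}. In the commutator with $\ell\CL_\FM$, at most $i-1$ derivatives fall on $R$. If $\ell$ or $\FM$ carries more than $k-3$ derivatives, then $R$ carries at most one, and it is bounded uniformly in $x$ by $\|R\|_3\le\|R\|_{i-1}$.

Set $y_i=\sum_{|I|=i}\|Z^IR\|_{1/N_*}^2$. From \eqref{ener}, \eqref{co2} and Young's inequality,
$$
y_i'+\frac\delta\vps y_i\le\frac C\vps\sum_{i'<i}y_{i'}+C\Big(1+\frac{\delta_1}\vps\Big)\|R\|_j^2+C\vps\|S\|_j^2 .
$$
Let $y=\sum_{i\le j}\kappa^iy_i$. Fix $\kappa>0$ so small that the first term on the right is absorbed, and then take $\delta_1$ and $\vps$ small. We obtain $y'+\frac{\delta}{2\vps}y\le C\vps\|S\|_j^2$. Since $y$ is comparable to $\|R\|_j^2$, this gives \eqref{lowest}.
\end{proof}

We decrease $\delta_2$ so that $\delta_2\le\delta_0\ell_*$, where $\ell_*=\min_\CU\ell$, and we define
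$$
\eta(t)=\vps+e^{-\delta_2(t-t_1)/\vps},\qquad N=\FM+\eta\mu .
$$
Then
\begin{equation}\label{eta}
\eta'\ge-\frac{\delta_2}\vps\eta,\qquad\int_{t_1}^{t_0}\frac\eta\vps\,dt\le t_0+\frac1{\delta_2},\qquad N\lesssim\mu,\qquad N(t_1)\ge\mu(t_1).
\end{equation}
Proposition \ref{low} applied to \eqref{micro}, together with \eqref{TM}, yields
\begin{equation}\label{Gsmall}
\|G\|_{k-2}\lesssim\eta,\qquad\|G\|_{k-1}\lesssim\eta Y .
\end{equation}
The second estimate uses both Maxwellians and controls $Y$.

\begin{proposition}\label{top}
Assume \eqref{apriori}, with $\delta_1$ and $\vps$ small. Then $Y\lesssim1$ on $[t_1,t_2]$.
\end{proposition}
\begin{proof}
We proceed in three steps.

\smallskip
\noindent\underline{\it Step 1. The corrected derivatives.}
Let $|I|=k$, and write $Z^I\FM=\FM\,Z^I\log\FM+r_I$. Then $r_I/\FM$ is a polynomial in the derivatives of $\log\FM$ of order at most $k-1$, and each of its monomials has total order $k$. Hence
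\begin{equation}\label{r}
\|r_I\|_{1/\mu}\lesssim1,\qquad\|\CT r_I\|_{1/\mu}\lesssim Y .
\end{equation}
Define
$$
W_I=Z^IF-r_I=\FM\,Z^I\log\FM+Z^IG .
$$
The fields \eqref{Z} map $z(t,x)\cdot\psi$ to a function of the same form. So $Z^I\log\FM$ is a collision invariant, and $\CL_\FM W_I=\CL_\FM Z^IG$. Since $\CC(F,F)=-\CL_\FM G+\CC(G,G)$, we get from \eqref{kin} that
\begin{equation}\label{W}
\CT W_I+\frac\ell\vps\CL_\FM W_I=S_I:=[\CT,Z^I]F-\CT r_I+\frac1\vps\Big\{Z^I\big(\ell\CC(G,G)\big)-[Z^I,\ell\CL_\FM]G\Big\}.
\end{equation}
The first two terms of $S_I$ are $O(Y)$ in $L^2(1/\mu)$. Expand the braces by \eqref{leib}, and note that the term $\ell\CC(\FM,Z^IG)$ does not occur. If no factor of a term carries $k$ derivatives, that term is $O(\|G\|_{k-1})$. Otherwise it contains an undifferentiated factor $G$, and it is $O(Y\|G\|_2)$. By \eqref{Gsmall} and $\eta\ge\vps$,
\begin{equation}\label{S}
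\|S_I\|_{1/\mu}\lesssim\frac\eta\vps Y .
\end{equation}

\smallskip
\noindent\underline{\it Step 2. The energy inequality.}
Let $\phi=W_I/N$. By \eqref{Tmu}, \eqref{TM} and \eqref{eta},
$$
\CT N\ge-Cp^0\FM-\frac{\delta_2\eta}\vps\mu .
$$
To control the growth in $p^0$, we split the momenta at $p^0=\vps^{-1/2}$. Below this level we write $\phi=\Pi\phi+\phi^\perp$. Above it we use $p^0\FM\lesssim p^0e^{-\lambda_*p^0}\mu\lesssim\vps\mu\le N$. Thus
$$
\iint p^0\FM\phi^2\,d\bp\,dx\lesssim\vps^{-1/2}\|\phi^\perp\|_\FM^2+\|\phi\|_N^2 .
$$
Pair \eqref{W} with $\phi$, and use \eqref{ener}, \eqref{co1} and $\delta_2\le\delta_0\ell_*$. This gives
$$
\frac12\frac d{dt}\|\phi\|_N^2+\frac{\delta_0\ell_*}{\vps}\Big(\|\phi^\perp\|_\FM^2+\frac\eta2\|\phi\|_\mu^2\Big)
\le\frac{C}{\sqrt\vps}\|\phi^\perp\|_\FM^2+\frac{C\eta}\vps\|\phi\|_N^2+\|S_I\|_{1/\mu}\|\phi\|_\mu .
$$
The first term on the right is absorbed for small $\vps$. By \eqref{S}, the last one is at most $\frac{\delta_0\ell_*\eta}{2\vps}\|\phi\|_\mu^2+\frac{C\eta}\vps Y^2$. So $\CE=\sum_{|I|=k}\|W_I\|_{1/N}^2$ satisfies
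\begin{equation}\label{E}
\CE'\lesssim\frac\eta\vps\big(\CE+Y^2\big),\qquad\CE(t_1)\lesssim1 .
\end{equation}
The initial bound follows from $N(t_1)\ge\mu(t_1)$.

\smallskip
\noindent\underline{\it Step 3. Closing the estimate.}
From $N\lesssim\mu$, \eqref{r} and \eqref{apriori} we get $\|F\|_k^2\lesssim1+\CE$. Since $z$ is a smooth function of $U[F]$ and $G=F-\FM$, the quantities $\|z\|_{H^k}^2$ and $\|G\|_k^2$ obey the same bound. The energy inequality for \eqref{wave} gives $\|w(t)\|_{H^k}^2\lesssim1+\int_{t_1}^tY^2dt'$. Combining these bounds with \eqref{E},
$$
\CE(t)+Y(t)^2\lesssim1+\int_{t_1}^t\frac\eta\vps\big(\CE+Y^2\big)\,dt' .
$$
Gronwall's inequality and \eqref{eta} complete the proof.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Fix $\delta_1$ as required in Propositions \ref{low} and \ref{top}, and take $C_2\ge1$. By Proposition \ref{layer} we can then fix $\tau_1$ such that
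$$
C_2\sup_{\tau\ge\tau_1}\|G^h(\tau)\|_{k,\lambda_*}\le\delta_1/4 .
$$
From now on constants may depend on $\tau_1$. By \eqref{start}, the inequalities \eqref{apriori} are strict at $t_1$ when $\vps$ is small. Let $[t_1,t_2]$ be any interval on which the solution exists and \eqref{apriori} holds.

By Proposition \ref{top}, \eqref{TM}, \eqref{lowest} and \eqref{start},
\begin{equation}\label{imp1}
\|G\|_{k-1}\le\frac{\delta_1}4+C\vps,\qquad\int_{t_1}^{t_2}\|G\|_{k-1}\,dt\lesssim\vps .
\end{equation}
The pair $[\bar w,\bar z]$ solves \eqref{wave} and \eqref{macro} with $G=0$. For $[w,z]$, the function $G$ contributes $T[G]$ to \eqref{wave} and the right hand side to \eqref{macro}. Both are $O(\|G\|_{k-1})$ in $H^{k-2}$. Subtract the two systems, and apply the energy inequalities for wave equations and for symmetric hyperbolic systems. Since $[\bar w,\bar z]$ is smooth, the function $\Delta=\|[w-\bar w,z-\bar z]\|_{H^{k-2}}$ satisfies
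$$
\Delta(t)\lesssim\Delta(t_1)+\int_{t_1}^t\big(\Delta+\|G\|_{k-1}\big)\,dt' .
$$
By \eqref{start}, \eqref{imp1} and Gronwall's inequality, followed by interpolation with $Y\lesssim1$,
\begin{equation}\label{imp2}
\|[w-\bar w,z-\bar z]\|_{H^{k-2}}\lesssim\vps,\qquad\|[w-\bar w,z-\bar z]\|_{H^{k-1}}\lesssim\sqrt\vps .
\end{equation}
For small $\vps$, \eqref{imp1} and \eqref{imp2} improve \eqref{apriori} by a factor $2$, while $Y$ stays bounded. By continuity and Lemma \ref{local}, the solution exists up to $t_0$, and all these bounds hold on $[t_1,t_0]$. It is a smooth solution of \eqref{EB} with $F\ge0$. Lemma \ref{short} and \eqref{imp2} give \eqref{res1} at order $k-2$.

It remains to prove \eqref{res2}. The bound on $G^h$ is \eqref{decay}, and on $[0,t_1]$ the first bound follows from Lemma \ref{short}. For $t\ge t_1$ put $R=G-G^h(t/\vps)$. By \eqref{micro} and \eqref{Gh}, $R$ satisfies the hypotheses of Proposition \ref{low} with $H=G+G^h$ and
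$$
S=-\CT\FM-\sum_Zc_ZZG^h+\frac1\vps\Big\{(\ell_0\CL_{\FM_0}-\ell\CL_\FM)G^h+(\ell-\ell_0)\CC(G^h,G^h)\Big\}.
$$
By \eqref{TM}, \eqref{imp2} and \eqref{decay},
$$
\|S\|_{k-2}\lesssim1+\frac{t+\vps}\vps e^{-\delta t/\vps}\lesssim1 .
$$
Hence $\|R\|_{k-2}\lesssim\vps$, by \eqref{lowest} and \eqref{start}. Finally $F-\bM-G^h=R+(\FM-\bM)$, and $\|\FM-\bM\|_{k-2}\lesssim\vps$ by \eqref{imp2}. This is \eqref{res2} at order $k-2$, with $\lambda=\lambda(t_0)$. Since $k\ge8$ was arbitrary, Theorem \ref{main} is proved. \qed

\begin{thebibliography}{99}

\bibitem{And} H. Andr\'easson, Regularity of the gain term and strong $L^1$ convergence to equilibrium for the relativistic Boltzmann equation. {\it SIAM J. Math. Anal.} 27 (1996).

\bibitem{BC} D. Bancel and Y. Choquet-Bruhat, Existence, uniqueness, and local stability for the Einstein-Maxwell-Boltzmann system. {\it Comm. Math. Phys.} 33 (1973).

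\bibitem{Bob} A. V. Bobylev, Moment inequalities for the Boltzmann equation and applications to spatially homogeneous problems. {\it J. Stat. Phys.} 88 (1997).

\bibitem{Caflisch} R. E. Caflisch, The fluid dynamic limit of the nonlinear Boltzmann equation. {\it Comm. Pure Appl. Math.} 33 (1980).

\bibitem{CK} C. Cercignani and G. M. Kremer, {\it The Relativistic Boltzmann Equation: Theory and Applications}. Birkh\"auser, 2002.

\bibitem{CB} Y. Choquet-Bruhat, {\it General Relativity and the Einstein Equations}. Oxford University Press, 2009.

\bibitem{DYY} R. Duan, D. Yang and H. Yu, Compressible fluid limit for smooth solutions to the Landau equation. arXiv:2207.01184.

\bibitem{DE} M. Dudy\'nski and M. L. Ekiel-Je\.zewska, On the linearized relativistic Boltzmann equation. I. Existence of solutions. {\it Comm. Math. Phys.} 115 (1988).

\bibitem{Ehlers} J. Ehlers, General relativity and kinetic theory. In {\it General Relativity and Cosmology} (R. K. Sachs, ed.), Academic Press, 1971.

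\bibitem{FJS} D. Fajman, J. Joudioux and J. Smulevici, A vector field method for relativistic transport equations with applications. {\it Anal. PDE} 10 (2017).

\bibitem{GS} R. T. Glassey and W. A. Strauss, Asymptotic stability of the relativistic Maxwellian. {\it Publ. Res. Inst. Math. Sci.} 29 (1993).

\bibitem{GJJ} Y. Guo, J. Jang and N. Jiang, Local Hilbert expansion for the Boltzmann equation. {\it Kinet. Relat. Models} 2 (2009).

\bibitem{GuoStrain} Y. Guo and R. M. Strain, Momentum regularity and stability of the relativistic Vlasov-Maxwell-Boltzmann system. {\it Comm. Math. Phys.} 310 (2012).

\bibitem{GX} Y. Guo and Q. Xiao, Global Hilbert expansion for the relativistic Vlasov-Maxwell-Boltzmann system. {\it Comm. Math. Phys.} 384 (2021).

\bibitem{Gus} T. Gustafsson, Global $L^p$-properties for the spatially homogeneous Boltzmann equation. {\it Arch. Ration. Mech. Anal.} 103 (1988).

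\bibitem{Israel} W. Israel, Relativistic kinetic theory of a simple gas. {\it J. Math. Phys.} 4 (1963).

\bibitem{Lachowicz} M. Lachowicz, On the initial layer and the existence theorem for the nonlinear Boltzmann equation. {\it Math. Methods Appl. Sci.} 9 (1987).

\bibitem{LR} H. Lee and A. D. Rendall, The Einstein-Boltzmann system and positivity. {\it J. Hyperbolic Differ. Equ.} 10 (2013).

\bibitem{LLXZ} Y. Lei, S. Liu, Q. Xiao and H. Zhao, Hilbert expansion for kinetic equations with non-relativistic Coulomb collision. arXiv:2209.15201.

\bibitem{LLXZ2} Y. Lei, S. Liu, Q. Xiao and H. Zhao, Global Hilbert expansion for some non-relativistic kinetic equations. arXiv:2310.11745.

\bibitem{Lions} P.-L. Lions, Compactness in Boltzmann's equation via Fourier integral operators and applications. I. {\it J. Math. Kyoto Univ.} 34 (1994).

\bibitem{LYY} T.-P. Liu, T. Yang and S.-H. Yu, Energy method for Boltzmann equation. {\it Phys. D} 188 (2004).

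\bibitem{Majda} A. Majda, {\it Compressible Fluid Flow and Systems of Conservation Laws in Several Space Variables}. Springer, 1984.

\bibitem{Nishida} T. Nishida, Fluid dynamical limit of the nonlinear Boltzmann equation to the level of the compressible Euler equation. {\it Comm. Math. Phys.} 61 (1978).

\bibitem{OWX} Z. Ouyang, L. Wu and Q. Xiao, Hilbert expansion for Coulomb collisional kinetic models. arXiv:2207.00126.

\bibitem{Per} B. Perthame, Introduction to the collision models in Boltzmann's theory. In {\it Modeling of Collisions} (P.-A. Raviart, ed.), Gauthier-Villars, 1998.

\bibitem{SS} J. Speck and R. M. Strain, Hilbert expansion from the Boltzmann equation to relativistic fluids. {\it Comm. Math. Phys.} 304 (2011).

\bibitem{SY} R. M. Strain and S.-B. Yun, Spatially homogeneous Boltzmann equation for relativistic particles. {\it SIAM J. Math. Anal.} 46 (2014).

\bibitem{UA} S. Ukai and K. Asano, The Euler limit and initial layer of the nonlinear Boltzmann equation. {\it Hokkaido Math. J.} 12 (1983).

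\bibitem{WXZ} Y. Wang, H. Xiong and H. Zhang, Hydrodynamic limit and Newtonian limit from the relativistic Vlasov-Maxwell-Boltzmann system to the classical Euler-Poisson system. arXiv:2605.16382.

\bibitem{Wen} B. Wennberg, Regularity in the Boltzmann equation and the Radon transform. {\it Comm. Partial Differential Equations} 19 (1994).

\bibitem{Yong} W.-A. Yong, Singular perturbations of first-order hyperbolic systems with stiff source terms. {\it J. Differential Equations} 155 (1999).

\end{thebibliography}

\end{document}
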